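\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathbb V}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Failure of Poisson Statistics for Toeplitz Matrices]{On the Failure of Poisson Statistics in the Bulk of the Spectrum of Random Toeplitz Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Following numerical observations of Hammond and Miller, Sen and Vir\'ag conjectured that the eigenvalue process of a real symmetric random Toeplitz matrix is asymptotically Poisson away from the edge. We disprove this conjecture for every choice of independent standardized entries satisfying the Lindeberg condition. At large fixed energies, most eigenvalues have a partner of opposite parity within a small fraction of the mean spacing. Poisson statistics fail at almost every energy $|x|\geq 9/2$ at which the limiting density is positive. The estimate is governed by an explicit function, computed from the corner entry of the resolvent.
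\end{abstract}

\maketitle

\section{\bf Introduction and Formulation of Main Results}
\label{sec:intro}

Let $X_N=\frac{1}{\sqrt N}T_N$ be a real symmetric random Toeplitz matrix,
\[
(T_N)_{jk}=a_{|j-k|},\qquad 1\leq j,k\leq N .
\]
The real random variables $a_0,\ldots,a_{N-1}$ are independent, and their distributions may depend on the index and on $N$. We require that
\begin{equation}
\label{moments}
\E a_k=0,\qquad \V a_k=1,\qquad 0\leq k\leq N-1,
\end{equation}
where $\V$ stands for the variance, and that for every $\epsilon>0$
\begin{equation}
\label{lind}
L_N(\epsilon):=\frac1N\sum_{k=0}^{N-1}\E\left(a_k^2\,1_{\{|a_k|>\epsilon\sqrt N\}}\right)\to0
\quad\text{as } N\to\infty .
\end{equation}
Every i.i.d. sequence satisfying (\ref{moments}) also satisfies (\ref{lind}). We write $\lambda_1,\ldots,\lambda_N$ for the eigenvalues of $X_N$.

The problem of the limiting spectral distribution of $X_N$ was posed by Bai \cite{B}. It was solved by Bryc, Dembo, and Jiang \cite{BDJ} and by Hammond and Miller \cite{HM}. Sen and Vir\'ag \cite{SV1} then proved that the limit has a density.

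\begin{theorem}[Theorem 1.1 in \cite{BDJ}, Theorem 1 in \cite{SV1}]
\label{thm:known}
Let $a_0,a_1,\ldots$ be an i.i.d. sequence satisfying (\ref{moments}). Then $\frac1N\sum_i\delta_{\lambda_i}$ converges weakly, almost surely, to a non-random symmetric probability measure $\gamma$ that does not depend on the distribution of $a_0$. The measure $\gamma$ has unbounded support and a bounded density $\rho$.
\end{theorem}

Under a $2+\epsilon$ moment assumption, the largest eigenvalue of $X_N$ is asymptotic to a constant multiple of $\sqrt{\log N}$ (\cite{SV2}). Thus every fixed energy $x\in\R$ lies away from the edge. The local statistics near $x$ are described by the point process
\begin{equation}
\label{process}
\Xi_N(x,c_N):=\sum_{i=1}^N\delta_{c_N(\lambda_i-x)},
\end{equation}
the natural normalization being $c_N=N\rho(x)$. Hammond and Miller \cite{HM} observed numerically that the spacings look Poissonian. Sen and Vir\'ag formulated the following conjecture, both for Gaussian entries and for general entries under suitable moment conditions.

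\begin{conjecture}[Conjecture 6 in \cite{SV2}]
\label{conj}
Away from the edge, the suitably normalized eigenvalue process of $T_N$ converges to the standard Poisson process on $\R$.
\end{conjecture}

Let $J$ be the permutation matrix with $Je_k=e_{N+1-k}$. Since $J$ commutes with $X_N$, we can fix a real orthonormal basis $u_1,\ldots,u_N$ such that
\[
X_Nu_i=\lambda_iu_i,\qquad Ju_i=\varepsilon_iu_i,\qquad \varepsilon_i=\pm1 .
\]
We call $\lambda_i$ even or odd according to its parity $\varepsilon_i$. Bogomolny \cite{Bo} found numerically that each parity class is close to the semi-Poisson process, while the full spectrum is close to Poisson; see also \cite{BG}. We know of no earlier rigorous result that proves or disproves Conjecture \ref{conj} at any fixed energy.

We show that Conjecture \ref{conj} is false. Define
\begin{equation}
\label{defg}
\xi(x):=\gamma((x,\infty))+\tfrac12\,x\rho(x),\qquad g(x):=\sin(\pi\xi(x)).
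\end{equation}
It is proved below that, for almost every $x$, one has $0\leq\xi(x)\leq1$ and
\begin{equation}
\label{gbound}
0\leq g(x)\leq\sqrt\pi\left(\frac2{|x|}+\frac{|x|}2\right)e^{-x^2/4}.
\end{equation}
For $t>0$, we call $\lambda_i$ \emph{$t$-unpaired} if $|\lambda_i-\lambda_j|\geq t/N$ for all $j$ with $\varepsilon_j=-\varepsilon_i$. Let $Z_N(I,t)$ be the number of $t$-unpaired eigenvalues in a set $I$.

\begin{theorem}
\label{thm:pair}
Let $X_N$ be a random Toeplitz matrix (\ref{moments})--(\ref{lind}). Then, for every $t>0$ and every bounded interval $I$,
\begin{equation}
\label{pair}
\limsup_{N\to\infty}\frac1N\,\E Z_N(I,t)\leq\int_I\left(\frac{2g(x)\rho(x)}{t}\right)^{1/2}dx .
\end{equation}
\end{theorem}

To read (\ref{pair}) locally, put $t=s/\rho(x)$. Among the eigenvalues near $x$, the proportion with no partner of opposite parity within $s$ mean spacings is at most $\sqrt{2g(x)/s}$. By (\ref{gbound}), this tends to zero as $|x|\to\infty$. In a Poisson process, the proportion of points with no neighbor at all within $s$ mean spacings is $e^{-2s}$.

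\begin{theorem}
\label{thm:main}
Let $X_N$ be a random Toeplitz matrix (\ref{moments})--(\ref{lind}).

(i) For $\gamma$-almost every $x$ with $g(x)<1/(8e)$, the process $\Xi_N(x,N\rho(x))$ does not converge in distribution to the standard Poisson process. This applies to $\gamma$-almost every $x$ with $|x|\geq 9/2$, a set of positive $\gamma$-measure.

(ii) Suppose that the entries are standard Gaussian, and let
\[
\mathcal E:=\{x:\ \rho(x)\leq 8e\,g(x)\,e^{-x^2/4}\}.
\]
For almost every $x\notin\mathcal E$, there is no non-random sequence $c_N>0$ for which $\Xi_N(x,c_N)$ converges in distribution to the standard Poisson process. Moreover, for $u\geq2$,
\begin{equation}
\label{exceptional}
\frac{\gamma(\mathcal E\cap\{|x|>u\})}{\gamma(\{|x|>u\})}\leq 8\pi e\left(\frac2u+\frac u2\right)e^{-u^2/4}.
\end{equation}
\end{theorem}

Part (ii) shows that the conjecture cannot be rescued by a different normalization.

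\begin{remark}
Averaging over the energy does not rescue it either. Poisson statistics predict that $N\int_I\rho e^{-2t\rho}dx+o(N)$ eigenvalues in $I$ have no neighbor within $t/N$. Take $t=1/(4\rho(x))$. For $\gamma$-almost every $x$ in part (i), this prediction violates (\ref{pair}) on all sufficiently short fixed intervals $I$ centered at $x$, by the Lebesgue differentiation theorem.
\end{remark}

\begin{remark}
The constants are not optimal. We do not identify the limiting process. Near the center of the spectrum $g$ is close to $1$, and our results do not decide whether the statistics are Poisson there.
\end{remark}

The proof reduces the problem to one about matrix entries of functions of $X_N$. Such entries were studied for Wigner matrices by O'Rourke, Renfrew, and Soshnikov \cite{ORS}, following \cite{PRS}. They truncate under a Lindeberg condition, regard $f(X_N)_{11}$ as an integral against a random spectral measure, and use the Schur complement formula to express a corner of the resolvent through quadratic forms in the removed rows.

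For a Toeplitz matrix, the removed row is not independent of the remaining minor. We therefore read the formula in the opposite direction: we compute the corner entry first and deduce the quadratic form. These two quantities control the local statistics because the commutator of $X_N$ with the shift has rank at most two. This is the classical displacement structure of Toeplitz matrices \cite{KKM}. Up to the reflection $J$, the commutator is built from the corner vector and the removed row. For a symmetric circulant matrix and the cyclic shift, the commutator vanishes and all but at most two eigenvalues are exactly paired. Theorem \ref{thm:pair} measures how much of this degeneracy survives.

Section \ref{sec:prelim} contains the truncation and a deterministic inequality for unpaired eigenvalues. The limits of the matrix entries are computed in Section \ref{sec:entries}, and the main theorems are proved in Section \ref{sec:proofs}. The Appendix collects spectral averaging bounds for Gaussian entries and the proof of (\ref{gbound}).

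\section{\bf Preliminary Results}
\label{sec:prelim}

Our first lemma is a simpler variant of Lemma 2.1 in \cite{ORS}.

\begin{lemma}
\label{lem:trunc}
Under (\ref{moments})--(\ref{lind}), there exist $\delta_N\to0$ and independent random variables $\tilde a_0,\ldots,\tilde a_{N-1}$ such that
\begin{equation}
\label{truncated}
\E\tilde a_k=0,\quad |\tilde a_k|\leq\delta_N\sqrt N,\quad \V\tilde a_k\leq1,\quad \frac1N\sum_k\V\tilde a_k\to1,
\end{equation}
and $N^{-1/2}\sum_k|a_k-\tilde a_k|\to0$ in probability.
\end{lemma}

\begin{proof}
Choose $\epsilon_N\to0$ so slowly that $L_N(\epsilon_N)/\epsilon_N^2\to0$. Let $A_k$ be the event $\{|a_k|>\epsilon_N\sqrt N\}$, and set
\[
b_k=\E(a_k1_{A_k}),\qquad \tilde a_k=a_k1_{A_k^c}+b_k,\qquad \delta_N=2\epsilon_N .
\]
Then $1-\V\tilde a_k=\E(a_k^21_{A_k})+b_k^2\leq2\E(a_k^21_{A_k})$, and (\ref{truncated}) follows. The probability that some $A_k$ occurs is at most $L_N(\epsilon_N)/\epsilon_N^2$. If none occurs, then
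\[
N^{-1/2}\sum_k|a_k-\tilde a_k|=N^{-1/2}\sum_k|b_k|\leq L_N(\epsilon_N)/\epsilon_N. \qedhere
\]
\end{proof}

Let $\tilde X_N$ be the matrix built from the $\tilde a_k$. The norm of a symmetric matrix is at most its largest absolute row sum, so $\|X_N-\tilde X_N\|\to0$ in probability. Consequently, for every continuous $f$ vanishing at infinity,
\begin{equation}
\label{fclose}
\|f(X_N)-f(\tilde X_N)\|\to0\quad\text{in probability}.
\end{equation}
Indeed, for $f(x)=(z-x)^{-1}$ with $z\in\C\setminus\R$ this follows from the resolvent identity, and such functions span a dense subspace.

We denote the trace norm by $\|\cdot\|_1$. The next result is due to Bhatia, Davis, and McIntosh \cite{BDM}. For the value $\pi/2$ of the constant, see Section VII.2 of \cite{Bh}.

\begin{proposition}
\label{prop:sylv}
Let $\Lambda$ and $\Lambda'$ be Hermitian matrices, possibly of different sizes, whose spectra are at distance at least $d>0$. If $\Lambda M-M\Lambda'=Y$, then $\|M\|_1\leq\frac{\pi}{2d}\|Y\|_1$.
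\end{proposition}

Let $S$ be the shift, given by $Se_k=e_{k+1}$ for $k<N$ and $Se_N=0$. Put $a_N:=0$, and define
\[
K:=\frac{S-S^T}{2\mathrm i},\qquad r:=\frac1{\sqrt N}(a_1,\ldots,a_N)^T .
\]
The matrix $K$ is Hermitian and $\|K\|\leq1$. With $\alpha_i=\langle u_i,e_1\rangle$ and $\beta_i=\langle u_i,r\rangle$, we introduce the random spectral measures
\begin{equation}
\label{measures}
\mu_N:=\sum_i\alpha_i^2\,\delta_{\lambda_i},\qquad \nu_N:=\sum_i\beta_i^2\,\delta_{\lambda_i}.
\end{equation}
Thus $\int f\,d\mu_N=f(X_N)_{11}$ and $\int f\,d\nu_N=\langle r,f(X_N)r\rangle$.

\begin{lemma}
\label{lem:comm}
Let $M_{ij}=\frac12\,u_i^T(S-S^T)u_j$. If $\varepsilon_i=\varepsilon_j$, then $M_{ij}=0$. If $\varepsilon_i=-\varepsilon_j$, then
\begin{equation}
\label{comm}
(\lambda_i-\lambda_j)M_{ij}=\alpha_i\beta_j+\beta_i\alpha_j .
\end{equation}
\end{lemma}

\begin{proof}
Since $S^T=JSJ$, we have $u_i^TS^Tu_j=\varepsilon_i\varepsilon_j\,u_i^TSu_j$. Hence $M_{ij}$ vanishes for equal parities and equals $u_i^TSu_j$ for opposite parities. Next,
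\[
(T_NS-ST_N)_{kl}=a_{|k-l-1|}\left(1_{\{l\neq N\}}-1_{\{k\neq1\}}\right)
=a_{|k-l-1|}\left(1_{\{k=1\}}-1_{\{l=N\}}\right).
\]
In matrix form,
\[
X_NS-SX_N=e_1r^T-(Jr)(Je_1)^T .
\]
Multiplying by $u_i^T$ on the left and by $u_j$ on the right gives
$(\lambda_i-\lambda_j)u_i^TSu_j=\alpha_i\beta_j-\varepsilon_i\varepsilon_j\beta_i\alpha_j$.
\end{proof}

\begin{proposition}
\label{prop:det}
Let $I\subset I'$ be intervals with $\operatorname{dist}(I,\R\setminus I')=\Delta>0$. For $\tau\geq0$, put $\varphi_\tau(y)=(\tau-|y|)_+$. Then, for every $t>0$ and every realization of the entries,
\begin{equation}
\label{det}
\tau Z_N(I,t)\leq\Tr\big(1_I(X_N)\varphi_\tau(K)\big)+\frac{\pi N}{t}\sqrt{\mu_N(I')\nu_N(I')}+\frac{\pi\|r\|}{\Delta}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal I_+$ and $\mathcal I_-$ be the sets of indices of the even and of the odd $t$-unpaired eigenvalues in $I$. Let $P_\pm$ be the orthogonal projection onto the span of $\{u_i:i\in\mathcal I_\pm\}$. Since $|K|=K\operatorname{sgn}(K)$, we have
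\[
\Tr(P_+|K|)\leq\|P_+K\|_1 .
\]
By Lemma \ref{lem:comm}, the right-hand side is the trace norm of the matrix $(M_{ij})$ with $i\in\mathcal I_+$ and $\varepsilon_j=-1$. We split its columns into a block $M'$, where $\lambda_j\in I'$, and a block $M''$, where $\lambda_j\notin I'$.

By (\ref{comm}), the block $M'$ solves an equation of the form considered in Proposition \ref{prop:sylv}, with diagonal $\Lambda,\Lambda'$ and $d=t/N$. Its right-hand side $Y$ is a sum of two matrices of rank at most one. Write $\mu_N^\pm$ and $\nu_N^\pm$ for the parts of (\ref{measures}) coming from the two parities. The Cauchy--Schwarz inequality gives
\[
\|Y\|_1\leq\sqrt{\mu_N^+(I')\nu_N^-(I')}+\sqrt{\nu_N^+(I')\mu_N^-(I')}\leq\sqrt{\mu_N(I')\nu_N(I')} .
\]
The same argument applies to $M''$, with $d=\Delta$ and with $\R$ in place of $I'$. Since $\mu_N(\R)=1$ and $\nu_N(\R)=\|r\|^2$, we obtain
\[
\Tr(P_+|K|)\leq\frac{\pi N}{2t}\sqrt{\mu_N(I')\nu_N(I')}+\frac{\pi\|r\|}{2\Delta}.
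\]
The same bound holds for $P_-$.

Finally, let $P=P_++P_-$. Then $\Tr P=Z_N(I,t)$ and $P\leq1_I(X_N)$. From $\tau\leq|y|+\varphi_\tau(y)$ and $\varphi_\tau\geq0$ we get
\[
\tau\Tr P\leq\Tr(P|K|)+\Tr\big(1_I(X_N)\varphi_\tau(K)\big),
\]
which proves (\ref{det}).
\end{proof}

The left-hand side of (\ref{det}) concerns the scale $1/N$. The right-hand side involves only spectral measures of fixed intervals, so its limit can be computed without a local law.

\section{\bf Mathematical Expectation and Variance of Matrix Entries}
\label{sec:entries}

We first treat polynomials, by the counting argument of \cite{BDJ} and \cite{HM}.

\begin{lemma}
\label{lem:mom}
Let $\tilde X_N$ be built from independent entries satisfying (\ref{truncated}), and fix $p\geq1$. Then, as $N\to\infty$:

(i) $\E(\tilde X_N^p)_{jj}=O(1)$, and $\E(\tilde X_N^p)_{jk}=o(1)$ for $j\neq k$, uniformly in the indices.

(ii) $\frac1N\E\Tr\tilde X_N^p\to\int x^p\,d\gamma$.

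(iii) $\E(\tilde X_N^p)_{11}\to m_p$ and $\V(\tilde X_N^p)_{11}\to0$. The numbers $m_p$ do not depend on the entries, and $m_2=1$.

The limits in (ii) and (iii) vanish for odd $p$ and are at most $(p-1)!!$ for even $p$.
\end{lemma}

\begin{proof}
We have
\[
(\tilde X_N^p)_{jk}=N^{-p/2}\sum\tilde a_{|s_1|}\cdots\tilde a_{|s_p|},
\]
where the sum runs over the steps $s_1,\ldots,s_p$ of the walks from $j$ to $k$ in $\{1,\ldots,N\}$. We group the walks by the partition of $\{1,\ldots,p\}$ into classes with equal $|s_l|$. A partition with $b$ classes arises from at most $2^pN^b$ walks. If it has a singleton class, the expectation of each such product is zero. Otherwise the expectation is at most $(\delta_N\sqrt N)^{p-2b}$ in absolute value, and the partition contributes $O(\delta_N^{p-2b})$. Thus only pairings contribute in the limit.

Fix a pairing and the signs of the steps. If the two signs in some pair agree, then $\sum_ls_l=k-j$ is a non-trivial linear equation for the $p/2$ absolute values, and the contribution is $O(1/N)$. If the signs are opposite in every pair, then $j=k$. This proves (i).

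In the remaining sums, (\ref{truncated}) allows us to replace all variances by $1$ at a cost $o(1)$. We may also drop the requirement that different pairs have different absolute values, at a cost $O(1/N)$. The walk is determined by its starting point and by the positions reached after the first step of each pair. The other positions are linear functions of these and must lie in $\{1,\ldots,N\}$. For the starting point $1$, the normalized count therefore converges to the volume of a polytope in $[0,1]^{p/2}$. After averaging over the starting point, it converges to the volume of a polytope in $[0,1]^{p/2+1}$. The sum of the latter volumes over pairings is the $p$-th moment of $\gamma$; see Section 3.2 of \cite{BDJ}. This proves (ii), the convergence of the expectation in (iii), and the last assertion. Clearly $m_2=1$.

For the second moment of $(\tilde X_N^p)_{11}$, we expand over two closed walks. Again only pairings of the $2p$ steps matter. Suppose that a pair joins the two walks. Its absolute value then appears exactly once in the equation $\sum_l s_l=0$ of the first walk, so the contribution is $O(1/N)$. The other pairings give $m_p^2+o(1)$.
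\end{proof}

The next proposition says that $X_N$ and $K$ are asymptotically independent in the classical sense.

\begin{proposition}
\label{prop:joint}
Assume (\ref{moments})--(\ref{lind}). For continuous functions $f$ and $\varphi$, with $f$ compactly supported,
\begin{equation}
\label{joint}
\frac1N\E\Tr\big(f(X_N)\varphi(K)\big)\to\int f\,d\gamma\cdot\frac1{2\pi}\int_0^{2\pi}\varphi(\sin\theta)\,d\theta .
\end{equation}
In particular, the mean empirical spectral distribution of $X_N$ converges weakly to $\gamma$.
\end{proposition}

\begin{proof}
By (\ref{fclose}), we may replace $X_N$ by $\tilde X_N$. The left-hand side is then the integral of $f\otimes\varphi$ against a probability measure on $\R\times[-1,1]$, with mixed moments
\[
\frac1N\sum_{j,k}\E(\tilde X_N^p)_{jk}\,(K^q)_{kj}.
\]
The entries of $K^q$ are bounded by $1$ and vanish for $|j-k|>q$. Also, $(K^q)_{jj}=\frac1{2\pi}\int_0^{2\pi}\sin^q\theta\,d\theta$ for $q<j\leq N-q$. By parts (i) and (ii) of Lemma \ref{lem:mom}, the mixed moments converge to those of the product measure in (\ref{joint}). That measure is determined by its moments.
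\end{proof}

We now turn to $\mu_N$ and $\nu_N$. For $\Im z>0$, let $R_N(z)=(z-X_N)^{-1}$. For a finite measure $\sigma$, let
\[
\sigma'(x)=\lim_{h\downarrow0}\frac{\sigma([x-h,x+h])}{2h}.
\]
This limit exists almost everywhere and equals the density of the absolutely continuous part of $\sigma$.

\begin{proposition}
\label{prop:corner}
There exist probability measures $\mu$ and $\nu$ such that, for every random Toeplitz matrix (\ref{moments})--(\ref{lind}),
\begin{equation}
\label{weak}
\E\mu_N\to\mu,\qquad \E\nu_N\to\nu\quad\text{weakly}.
\end{equation}
For almost every $x$, one has $0\leq\xi(x)\leq1$ and
\begin{equation}
\label{product}
\pi\sqrt{\mu'(x)\nu'(x)}=g(x).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the corner entry.} By Lemma \ref{lem:mom}, the $m_p$ are the moments of a unique probability measure $\mu$, which has mean $0$ and variance $1$. The method of moments and (\ref{fclose}) show that $\mu_N\to\mu$ weakly in probability. Hence $\E\mu_N\to\mu$, and
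\begin{equation}
\label{R11}
R_N(z)_{11}\to m(z):=\int\frac{d\mu(x)}{z-x}\quad\text{in probability}.
\end{equation}

\emph{Step 2: the quadratic form.} Consider the bordered matrix
\[
\hat X_N:=\begin{pmatrix}a_0/\sqrt N& r^T\\ r& X_N\end{pmatrix}.
\]
It is a Toeplitz matrix of size $N+1$. After truncation its entries satisfy (\ref{truncated}), which permits $a_N=0$. Step 1 therefore applies to it, and $((z-\hat X_N)^{-1})_{11}\to m(z)$ in probability. By the Schur complement formula,
\[
\big((z-\hat X_N)^{-1}\big)_{11}=\Big(z-\frac{a_0}{\sqrt N}-\langle r,R_N(z)r\rangle\Big)^{-1}.
\]
It follows that
\begin{equation}
\label{form}
\int\frac{d\nu_N(x)}{z-x}=\langle r,R_N(z)r\rangle\to z-\frac1{m(z)}\quad\text{in probability}.
\end{equation}
Since $\mu$ has mean $0$ and variance $1$, the limit is the Stieltjes transform of a probability measure $\nu$. This is the first step of the Jacobi continued fraction for $m$.

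Let $\sigma$ be a vague limit point of $\E\nu_N$. Applying Fatou's lemma to minus the imaginary part of (\ref{form}), we see that the Poisson integral of $\sigma$ dominates that of $\nu$. Hence $\sigma\geq\nu$. Since $\E\nu_N(\R)=\E\|r\|^2\leq1$, we conclude that $\sigma=\nu$. This proves (\ref{weak}).

\emph{Step 3: the argument of $m$.} We use the classical relation between a corner entry of the resolvent and the spectral shift function; see e.g. \cite{K}. Because $\mu$ does not depend on the entries, we may take $a_0,a_1,\ldots$ to be a single sequence of independent random signs. Let $\xi_n(x)$ be the number of eigenvalues of $T_n/\sqrt n$ exceeding $x$, minus the same number for $T_{n-1}/\sqrt n$. By interlacing, $\xi_n(x)\in\{0,1\}$.

Deleting the first row and column of $T_n$ leaves $T_{n-1}$, so
\[
R_n(z)_{11}=\frac{\det(z-T_{n-1}/\sqrt n)}{\det(z-T_n/\sqrt n)} .
\]
For real $\lambda$ we have $\arg(z-\lambda)=\int_{-\infty}^\lambda\Im z\,|z-x|^{-2}dx$. Therefore
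\[
-\arg R_n(z)_{11}=\int_\R\frac{\Im z}{|z-x|^2}\,\xi_n(x)\,dx,
\]
where both sides lie in $(0,\pi)$. By (\ref{R11}), the Poisson integrals of the functions $\E\xi_n$ converge. Hence $\E\xi_n$ converges weak-$*$ in $L^\infty(\R)$ to a function $\zeta$ with $0\leq\zeta\leq1$. By Fatou's theorem on boundary values,
\begin{equation}
\label{arg}
\arg m(x+\mathrm i0)=-\pi\zeta(x)\quad\text{for almost every }x .
\end{equation}

To identify $\zeta$, we use the telescoping identity
\[
\frac1N\#\{i:\lambda_i>y\}=\frac1N\sum_{n=1}^N\xi_n\big(y\sqrt{N/n}\big).
\]
Take expectations and integrate against a continuous, compactly supported function $\psi(y)$. If $n/N\to v\in(0,1]$, the weak-$*$ convergence and a change of variables give
\[
\int\psi(y)\,\E\xi_n\big(y\sqrt{N/n}\big)\,dy\to\int\psi(y)\,\zeta(y/\sqrt v)\,dy .
\]
Write $F(y)=\gamma((y,\infty))$. By dominated convergence, $F(y)=\int_0^1\zeta(y/\sqrt v)\,dv$ for almost every $y$. The substitution $x=y/\sqrt v$ turns this into
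\[
\frac{F(y)}{y^2}=2\int_y^\infty\frac{\zeta(x)}{x^3}\,dx\quad(y>0),\qquad
\frac{F(y)}{y^2}=2\int_{-\infty}^y\frac{\zeta(x)}{|x|^3}\,dx\quad(y<0).
\]
In both cases $(F(y)/y^2)'=-2\zeta(y)/y^3$ almost everywhere. Since $F'=-\rho$, we obtain
\[
\zeta(y)=F(y)+\tfrac12\,y\rho(y)=\xi(y)\quad\text{for almost every }y .
\]

\emph{Step 4: the product of the densities.} For almost every $x$, the boundary value $m(x+\mathrm i0)$ is finite and non-zero, and
\[
\pi\mu'(x)=|\Im m(x+\mathrm i0)|,\qquad \pi\nu'(x)=\frac{|\Im m(x+\mathrm i0)|}{|m(x+\mathrm i0)|^2}.
\]
The second formula holds because $z-1/m(z)$ is the Stieltjes transform of $\nu$. By (\ref{arg}) and Step 3, the product of these two numbers is $\sin^2(\pi\xi(x))$. This is (\ref{product}).
\end{proof}

\section{\bf Proofs of Theorems \ref{thm:pair} and \ref{thm:main}}
\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
Fix $t>0$. The measures $\kappa_N=\frac1N\E Z_N(\cdot,t)$ are dominated by the mean empirical spectral distributions, which converge to $\gamma$. Hence every subsequence has a further subsequence converging weakly to a measure
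\[
d\kappa=p(x)\rho(x)\,dx,\qquad 0\leq p\leq1 .
\]
As $\kappa$ has no atoms, it suffices to prove that every such limit satisfies
\begin{equation}
\label{goal}
p(x)^2\rho(x)\leq\frac{2g(x)}t\quad\text{for almost every }x .
\end{equation}

Fix $x\in\R$, $h>0$, $\epsilon>0$, and $\tau\in[0,1]$. We apply Proposition \ref{prop:det} with
\[
I=[x-h,x+h],\qquad I'=[x-(1+\epsilon)h,\,x+(1+\epsilon)h],
\]
divide by $N$, and take expectations. The last term of (\ref{det}) contributes $O(1/N)$. For the middle term, the Cauchy--Schwarz inequality and (\ref{weak}) give
\[
\limsup_{N\to\infty}\E\sqrt{\mu_N(I')\nu_N(I')}\leq\sqrt{\mu(I')\nu(I')},
\]
because $I'$ is closed. For the first term we use Proposition \ref{prop:joint}, approximating $1_I$ from above by continuous functions. Since $\sin\theta\geq2\theta/\pi$ on $[0,\pi/2]$,
\[
\frac1{2\pi}\int_0^{2\pi}\varphi_\tau(\sin\theta)\,d\theta\leq\int_0^1(\tau-y)_+\,dy=\frac{\tau^2}2 .
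\]
Passing to the limit along the subsequence, we arrive at
\[
\tau\kappa(I)\leq\frac{\tau^2}2\gamma(I)+\frac\pi t\sqrt{\mu(I')\nu(I')} .
\]

Now let $x$ be a Lebesgue point of $\rho$ and of $p\rho$ at which (\ref{product}) holds. Divide by $2h$, let $h\to0$, and then let $\epsilon\to0$. This yields
\[
\Big(\tau p(x)-\frac{\tau^2}2\Big)\rho(x)\leq\frac{g(x)}t\quad\text{for all }\tau\in[0,1].
\]
The choice $\tau=p(x)$ gives (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a point configuration $\Xi$ on $\R$, let $H_t(\Xi)$ be the number of its points in $(0,1)$ that have no other point at distance less than $t$. Points are counted with multiplicity. For a Poisson process of intensity $c$, the functional $H_t$ is almost surely continuous in the vague topology, and its expectation is $ce^{-2ct}$. Put
\[
h_{N,t}(x):=\E H_t\big(\Xi_N(x,N)\big).
\]
An eigenvalue counted by $H_t(\Xi_N(x,N))$ is $t$-unpaired, and it is counted only when $x\in(\lambda_i-1/N,\lambda_i)$. Therefore, for every bounded interval $I$,
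\[
\int_Ih_{N,t}(x)\,dx\leq\frac1N\,\E Z_N\big(I+[0,1/N],\,t\big).
\]
Theorem \ref{thm:pair}, applied to slightly larger fixed intervals, gives
\begin{equation}
\label{hbound}
\limsup_{N\to\infty}\int_Ih_{N,t}(x)\,dx\leq\int_I\left(\frac{2g(x)\rho(x)}t\right)^{1/2}dx .
\end{equation}

(i) We apply Fatou's lemma and the Lebesgue differentiation theorem to (\ref{hbound}). Outside a set of $x$ of measure zero, we get
\[
\liminf_{N\to\infty}h_{N,t}(x)\leq\big(2g(x)\rho(x)/t\big)^{1/2}\quad\text{for all rational }t>0 .
\]
Take such an $x$ with $\rho(x)>0$, and suppose that $\Xi_N(x,N\rho(x))$ converges to the standard Poisson process. Then $\Xi_N(x,N)$ converges to the Poisson process of intensity $\rho(x)$. The continuous mapping theorem and Fatou's lemma give
\[
\liminf_{N\to\infty}h_{N,t}(x)\geq\rho(x)e^{-2t\rho(x)} .
\]
Hence $t\rho(x)e^{-4t\rho(x)}\leq2g(x)$ for all rational $t>0$, and by continuity for all $t>0$. Taking $t=1/(4\rho(x))$, we get $g(x)\geq1/(8e)$. This proves the first assertion.

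The right-hand side of (\ref{gbound}) is decreasing in $|x|$ for $|x|\geq2$. At $|x|=9/2$ it is less than $0.031$, whereas $1/(8e)>0.045$. Finally, $\gamma(\{|x|\geq9/2\})>0$, because $\gamma$ has unbounded support.

(ii) Let $w(x)=e^{-x^2/4}$. Let $Y_N(x)$ be the number of eigenvalues in $(x,x+1/N)$, and put $n_N(x)=\E Y_N(x)$. By Proposition \ref{prop:wegner} in the Appendix,
\begin{equation}
\label{ui}
0\leq h_{N,t}\leq n_N\leq1,\qquad \sup_{N,x}\E Y_N(x)^2<\infty .
\end{equation}
We claim that if $\Xi_N(x,c_N)$ converges to the standard Poisson process for some sequence $c_N$, then, for every $t>0$,
\begin{equation}
\label{claim}
\liminf_{N\to\infty}\big(h_{N,t}(x)-e^{-2tw(x)}n_N(x)\big)\geq0 .
\end{equation}
It is enough to check this along subsequences for which $c_N/N\to c\in[0,\infty]$.

If $c=0$, then $Y_N(x)\to0$ in probability. By (\ref{ui}), $n_N(x)\to0$, and (\ref{claim}) holds.

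If $c>0$, then $c_N\to\infty$. Fatou's lemma and (\ref{wegner}) give
\[
1\leq\liminf_{N\to\infty}\E\,\#\{i:\ x<\lambda_i<x+1/c_N\}\leq w(x)/c .
\]
Thus $c\leq w(x)$, and $\Xi_N(x,N)$ converges to the Poisson process of intensity $c$. By the uniform integrability in (\ref{ui}), $n_N(x)\to c$ and $h_{N,t}(x)\to ce^{-2ct}$. This proves (\ref{claim}).

Fix a rational $t>0$, and let $A_t$ be the Borel set of those $x$ for which (\ref{claim}) holds. The bounded functions $n_N$ converge to $\rho$ weak-$*$ in $L^\infty(\R)$. Along a subsequence, $h_{N,t}$ converges weak-$*$ to a function $h_t$. By (\ref{hbound}), $h_t\leq(2g\rho/t)^{1/2}$ almost everywhere. On the other hand, Fatou's lemma on bounded Borel subsets of $A_t$ gives $h_t\geq e^{-2tw}\rho$ almost everywhere on $A_t$.

Consequently, at almost every $x$ at which some normalization has a standard Poisson limit,
\[
t\rho(x)e^{-4tw(x)}\leq2g(x)
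\]
for all rational $t>0$, and hence for all $t>0$. The choice $t=1/(4w(x))$ shows that $x\in\mathcal E$.

It remains to prove (\ref{exceptional}). We use $g\leq\pi\xi$, the bound $\int_u^\infty w\,dx\leq2w(u)/u$, and the fact that $xw(x)$ decreases for $x\geq2$. With $F(x)=\gamma((x,\infty))$,
\begin{align*}
\gamma(\mathcal E\cap(u,\infty))&\leq8\pi e\int_u^\infty w(x)\Big(F(x)+\frac{x\rho(x)}2\Big)dx\\
&\leq8\pi e\Big(\frac2u+\frac u2\Big)w(u)F(u).
\end{align*}
The negative half-line is treated by symmetry, since $\xi(-x)=1-\xi(x)$ almost everywhere.
\end{proof}

\appendix
\section{\bf Spectral Averaging for Gaussian Toeplitz Matrices}
\label{sec:app}

Spectral averaging was first applied to random Toeplitz matrices in \cite{SV1}. We need a version with a Gaussian weight, together with a second moment bound. The argument for the latter is that of Combes, Germinet, and Klein \cite{CGK}.

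\begin{proposition}
\label{prop:wegner}
Let the entries $a_k$ be standard Gaussian. Then, for every Borel set $B$,
\begin{equation}
\label{wegner}
\E\,\#\{i:\lambda_i\in B\}\leq N\sqrt{2/\pi}\int_Be^{-x^2/4}\,dx .
\end{equation}
The number of eigenvalues in an interval of length $1/N$ has second moment bounded by an absolute constant. In addition,
\begin{equation}
\label{rhobound}
\rho(x)\leq\pi^{-1/2}e^{-x^2/4}\quad\text{for almost every }x,
\end{equation}
and (\ref{gbound}) holds.
\end{proposition}

\begin{proof}
For $1\leq j\leq N$, let $\theta_j=\pi(j-\frac12)/N$, and define $v_j^\pm\in\R^N$ by
\[
v_j^+(k)=\frac{\cos\big(\theta_j(k-\frac{N+1}2)\big)}{\sqrt N},\qquad
v_j^-(k)=\frac{\sin\big(\theta_j(k-\frac{N+1}2)\big)}{\sqrt N}.
\]
Then $Jv_j^\pm=\pm v_j^\pm$. The matrix $Q_j=v_j^+(v_j^+)^T+v_j^-(v_j^-)^T$ has entries $N^{-1}\cos((k-l)\theta_j)$. Since $\sum_j\cos(n\theta_j)=0$ for $0<|n|<2N$, the sum $\sum_jQ_j$ is the identity.

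Let $d_1,\ldots,d_N$ be independent with density $\phi(x)=(4\pi)^{-1/2}e^{-x^2/4}$. The matrix $X^\circ=\sum_jd_jQ_j$ is Toeplitz, with entries $b_{|k-l|}/\sqrt N$, where
\[
b_n=\frac1{\sqrt N}\sum_jd_j\cos(n\theta_j),\qquad \E b_nb_{n'}=\delta_{nn'}(1+\delta_{n0}).
\]
Thus $X^\circ$ differs in distribution from $X_N$ only in that $b_0$ has variance $2$. The density of the law of $X_N$ with respect to that of $X^\circ$ is at most $\sqrt2$. It therefore suffices to study $X^\circ$.

Fix a parity and drop the superscript of $v_j^\pm$. On the corresponding eigenspace of $J$, the matrix $X^\circ$ acts as $D=\sum_jd_jv_jv_j^T$, and $\sum_jv_jv_j^T$ is the identity. For $v_j\neq0$, the rank one perturbation formula gives
\[
\langle v_j,(z-D)^{-1}v_j\rangle=\frac1{\omega_j(z)-d_j},
\]
where $\omega_j(z)$ does not depend on $d_j$ and $\Im\omega_j(z)>0$ for $\Im z>0$. The imaginary part of the right-hand side integrates to $-\pi$ over $d_j\in\R$. Hence
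\begin{equation}
\label{average}
\int_\R\langle v_j,1_B(D)v_j\rangle\,\mathrm dd_j\leq|B|,
\end{equation}
where $|B|$ is the Lebesgue measure of $B$. The bound is trivial if $v_j=0$.

If $Du=\lambda u$ and $\|u\|=1$, then $\sum_j\langle v_j,u\rangle^2=1$ and $\sum_jd_j\langle v_j,u\rangle^2=\lambda$. Since $1/\phi$ is convex,
\[
\frac1{\phi(\lambda)}\leq\sum_j\frac{\langle v_j,u\rangle^2}{\phi(d_j)} .
\]
Summing over the eigenvalues of $D$ in $B$ and using (\ref{average}), we get
\[
\E\sum_{\lambda\in B}\frac1{\phi(\lambda)}\leq\sum_j\E\,\frac{\langle v_j,1_B(D)v_j\rangle}{\phi(d_j)}\leq N|B| .
\]
So the mean counting measure of $D$ has density at most $N\phi$, and that of $X^\circ$ has density at most $2N\phi$. This proves (\ref{wegner}). It also proves (\ref{rhobound}), because the extra variance of $b_0$ only translates the spectrum by a quantity tending to zero in probability.

For $x>0$, we now have
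\[
g(x)\leq\pi\xi(x)\leq\sqrt\pi\Big(\int_x^\infty e^{-y^2/4}dy+\frac x2e^{-x^2/4}\Big)
\]
almost everywhere. Together with the symmetry of $g$, this gives (\ref{gbound}).

Finally, let $I$ be an interval of length $1/N$, and put
\[
Y=\Tr1_I(D)=\sum_j\langle v_j,1_I(D)v_j\rangle .
\]
Let $Y^{(j)}$ be the same count after $d_j$ is replaced by an independent copy. By interlacing, $Y\leq1+Y^{(j)}$, and $Y^{(j)}$ does not depend on $d_j$. By (\ref{average}),
\[
\E Y^2\leq\sum_j\E\big[\langle v_j,1_I(D)v_j\rangle(1+Y^{(j)})\big]\leq\|\phi\|_\infty(1+\E Y)\leq\|\phi\|_\infty(1+\|\phi\|_\infty).
\]
Adding the two parities completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} Z.~D. Bai, \emph{Methodologies in spectral analysis of large dimensional random matrices, a review}, Statist. Sinica \textbf{9} (1999), 611--677.

\bibitem{Bh} R. Bhatia, \emph{Matrix Analysis}, Graduate Texts in Mathematics 169, Springer, New York, 1997.

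\bibitem{BDM} R. Bhatia, C. Davis, and A. McIntosh, \emph{Perturbation of spectral subspaces and solution of linear operator equations}, Linear Algebra Appl. \textbf{52/53} (1983), 45--67.

\bibitem{Bo} E. Bogomolny, \emph{Spectral statistics of random Toeplitz matrices}, Phys. Rev. E \textbf{102} (2020), 040101(R).

\bibitem{BG} E. Bogomolny and O. Giraud, \emph{Statistical properties of structured random matrices}, Phys. Rev. E \textbf{103} (2021), 042213.

\bibitem{BDJ} W. Bryc, A. Dembo, and T. Jiang, \emph{Spectral measure of large random Hankel, Markov and Toeplitz matrices}, Ann. Probab. \textbf{34} (2006), 1--38.

\bibitem{CGK} J.-M. Combes, F. Germinet, and A. Klein, \emph{Generalized eigenvalue-counting estimates for the Anderson model}, J. Stat. Phys. \textbf{135} (2009), 201--216.

\bibitem{HM} C. Hammond and S.~J. Miller, \emph{Distribution of eigenvalues for the ensemble of real symmetric Toeplitz matrices}, J. Theoret. Probab. \textbf{18} (2005), 537--566.

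\bibitem{KKM} T. Kailath, S.-Y. Kung, and M. Morf, \emph{Displacement ranks of matrices and linear equations}, J. Math. Anal. Appl. \textbf{68} (1979), 395--407.

\bibitem{K} S. Kerov, \emph{Interlacing measures}, in: Kirillov's Seminar on Representation Theory, Amer. Math. Soc. Transl. Ser. 2, vol. 181 (1998), 35--83.

\bibitem{ORS} S. O'Rourke, D. Renfrew, and A. Soshnikov, \emph{On fluctuations of matrix entries of regular functions of Wigner matrices with non-identically distributed entries}, J. Theoret. Probab. \textbf{26} (2013), 750--780.

\bibitem{PRS} A. Pizzo, D. Renfrew, and A. Soshnikov, \emph{Fluctuations of matrix entries of regular functions of Wigner matrices}, J. Stat. Phys. \textbf{146} (2012), 550--591.

\bibitem{SV1} A. Sen and B. Vir\'ag, \emph{Absolute continuity of the limiting eigenvalue distribution of the random Toeplitz matrix}, Electron. Commun. Probab. \textbf{16} (2011), 706--711.

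\bibitem{SV2} A. Sen and B. Vir\'ag, \emph{The top eigenvalue of the random Toeplitz matrix and the sine kernel}, Ann. Probab. \textbf{41} (2013), 4050--4079.

\end{thebibliography}

\end{document}
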